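\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm}
\usepackage[noend]{algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\Fo}{\mathsf{F_0}}
\newcommand{\Probe}{\mathsf{Probe}}
\newcommand{\Scale}{\mathsf{Scale}}
\newcommand{\Ctr}{\mathsf{Center}}

\title{Distinct Elements in Streams of Subcubes:\\ Beating the Karp--Luby--Madras Bound for DNF Counting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A DNF formula with $m$ terms of width at most $w$ is a stream of $m$ subcubes, and its number of solutions is the number of distinct elements in that stream. Since the work of Karp, Luby and Madras in 1989, the best running time for estimating this number within a factor $1\pm\eps$ has been proportional to $m/\eps^2$. That bound is optimal when the sets are accessed only by size, sampling and membership queries.

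We show that it is not optimal for DNF formulas. For every $0<\gamma\le 1/2$ we give an algorithm with running time $\tO(w\,(m\eps^{-\gamma}+\eps^{-O(\log(1/\gamma))}))$, so the cost per term is an arbitrarily small power of $1/\eps$. It also has a one-pass version. A second algorithm runs in time $\tO(mw+m\eps^{-1.262}+m^{0.56}\eps^{-2})$. Both rest on a new sharp inequality for unions of subcubes, which has a short inductive proof.
\end{abstract}

\section{Introduction}

The Distinct Elements problem asks for the size of the union of a stream of singletons. Chakraborty, Vinodchandran and Meel~\cite{CVM22} solve it by a textbook sampling algorithm, distilled from their algorithm for streams of succinctly described sets~\cite{MVC21}. We study the classical case of the latter problem, in which the sets are subcubes.

A \emph{term} $T$ is a consistent set of literals over the variables $x_1,\dots,x_n$. Its \emph{width} is $|T|$, and $[T]\subseteq\{0,1\}^n$ is the subcube of assignments that satisfy all its literals.

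\begin{problem}[Approximate DNF counting]\label{prob}
Given terms $T_1,\dots,T_m$ of width at most $w$ and $0<\eps\le1/2$, let $\Fo=|[T_1]\cup\dots\cup[T_m]|$. Output $c$ such that
\[\Pr[(1-\eps)\Fo\le c\le(1+\eps)\Fo]\ge 3/4.\]
\end{problem}

The median of $O(\log(1/\delta))$ runs has failure probability $\delta$. We assume that every variable occurs, so $n\le mw$. The notation $\tO$ hides a fixed power of $\log(mw/\eps)$, and $\log$ has base $2$.

For singletons, higher accuracy costs almost no extra time per item. For terms, the algorithm of Karp, Luby and Madras~\cite{KLM89} performs $\Theta(m/\eps^2)$ term evaluations. To our knowledge, every later algorithm for general DNF formulas also has a worst-case bound of at least $m/\eps^2$. Bringmann, Larsen, Nusser, Rotenberg and Wang~\cite{BLNRW25} proved that $\Omega(m/\eps^2)$ queries are necessary when the sets are given by size, sampling and membership oracles. Section~\ref{sec:related} discusses earlier work in more detail.

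We prove that Problem~\ref{prob} can be solved polynomially faster.
\begin{itemize}
\item For every $0<\gamma\le 1/2$, time $\tO(w\,(m\eps^{-\gamma}+\eps^{-O(\log(1/\gamma))}))$ suffices (Theorem~\ref{thm:main}). Taking $\gamma=1/(2\log(1/\eps))$ gives relative error $m^{-\Omega(1/\log\log m)}$ in near-linear time $\tO(mw)$. In that time the classical bound gives only inverse polylogarithmic error.
\item Time $\tO(mw+m\eps^{-1.262}+m^{0.56}\eps^{-2})$ suffices (Theorem~\ref{thm:second}). Apart from the time to read the input, this saves a polynomial factor over $m/\eps^2$ whenever $1/\eps$ is a fixed power of $m$, however small or large.
\item The first algorithm can run in one pass, in space that depends only polylogarithmically on $m$ (Theorem~\ref{thm:stream}).
\end{itemize}

The idea is as follows. A small subcube meets few points of a linear sample, and Gaussian elimination finds them, so only large subcubes are expensive. But many large subcubes cannot each add a tiny piece to the union unless these pieces are negligible in total. This phenomenon was discovered by Lovett, Wu and Zhang~\cite{LWZ21}, and Lemma~\ref{lem:ineq} gives it a sharp relative-error form. It remains to find the few large subcubes that matter, at a cost far below $1/\eps^2$ per term. The first algorithm does so by randomly identifying variables and discarding the terms that become duplicates.

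The results concern unweighted counting, and the constant in the exponent $O(\log(1/\gamma))$ is large. Whether time $\tO(mw)+\mathrm{poly}(1/\eps)$ is possible remains open.

\section{A Simple Algorithm}

Let $\nu$ be the uniform probability measure on the cube. For a list $S=(T_1,T_2,\dots)$ of terms, write
\[
P_i=[T_i]\setminus\bigcup_{j<i}[T_j],\qquad \alpha_i=2^{-|T_i|},\qquad r_i=\frac{\nu(P_i)}{\alpha_i},\qquad \mu(S)=\sum_i\nu(P_i).
\]
Thus $r_i$ is the fraction of $[T_i]$ that is new, and $\mu(S)$ is the measure of the union. For the input list we write $\mu=\Fo/2^n$, and we let $w_0$ be the smallest width.

We use two sampling subroutines, both constructed in Section~\ref{sec:probe}. The first counts the points of each $P_i$ in a pairwise independent sample of size about $2^D$. The second finds the order of magnitude of $\mu$.

\begin{lemma}\label{lem:probe}
Let $S$ be a list of input terms in any order, and let $0\le D\le w_0+O(\log(1/\eps))$ be an integer. There are nonnegative integer random variables $h_i$, one for each term of $S$, such that for every set $I$ of indices
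\[
\E\sum_{i\in I}h_i=2^D\sum_{i\in I}\nu(P_i),\qquad \mathrm{Var}\sum_{i\in I}h_i\le\E\sum_{i\in I}h_i .
\]
A procedure $\Probe(S,D)$ returns them except with probability $(\eps/m)^{\kappa}$, for any desired constant $\kappa$. Its expected running time is $\tO(w|S|+2^D\sum_i\alpha_i)$.
\end{lemma}

\begin{lemma}\label{lem:scale}
A procedure $\Scale$ runs in time $\tO(mw)$ and, with probability at least $0.9$, returns an integer $W\ge0$ with
\begin{equation}\label{eq:W}
2^{-W-14}\le\mu\le2^{-W}.
\end{equation}
\end{lemma}

Under~\eqref{eq:W} every term has width at least $W$. Set
\[
\ell=\lceil2\log(1/\eps)\rceil+23,\qquad b=48\ell,\qquad
k=\Big\lceil\frac{2(52\ell)^2}{\gamma\ln(1/\eps)}\Big\rceil,\qquad R=\lceil2\ell\eps^{-\gamma}\rceil .
\]
Call a term \emph{large} if $|T|\le W+\ell$, and \emph{small} otherwise. A random \emph{coloring} $\pi$ sends each variable independently to one of the $2k$ literals over new variables $y_1,\dots,y_k$, chosen uniformly. It extends to negated variables and to sets of literals.

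The routine $\Ctr(T)$, given in Claim~\ref{cl:center}, takes a large term $T$. It returns a large term $C$ from a small stock, such that the symmetric difference of the two literal sets satisfies $|T\triangle C|\le b$. Its randomness is independent of the colorings. Its purpose is to split $T$ into a \emph{core} $T\cap C$, which takes few values, and at most $b$ further literals.

\begin{algorithm}[ht]
\caption{}\label{alg:one}
\begin{algorithmic}[1]
\Statex \textbf{Input} Terms $T_1,\dots,T_m$, $\eps$, $\gamma$
\State $W\gets\Scale$; $\mathcal L\gets$ empty list; $\mathcal X\gets\emptyset$
\State Draw independent colorings $\pi_1,\dots,\pi_R$
\For{$i=1$ to $m$}
 \If{$T_i$ is small} append $T_i$ to $\mathcal L$
 \Else
  \State $K_i\gets T_i\cap\Ctr(T_i)$
  \State $\Sigma\gets\{(t,\,K_i,\,\pi_t(T_i\setminus K_i)):1\le t\le R\}$
  \If{$\Sigma\not\subseteq\mathcal X$} append $T_i$ to $\mathcal L$; $\mathcal X\gets\mathcal X\cup\Sigma$
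  \EndIf
 \EndIf
\EndFor
\State $(h_i)\gets\Probe(\mathcal L,W+\ell)$
\State \textbf{Output} $2^{n-W-\ell}\sum_i h_i$
\end{algorithmic}
\end{algorithm}

We call the elements of $\Sigma$ the \emph{signatures} of $T_i$. A large term is kept exactly when one of its signatures has not been seen before.

\subsection{Theoretical Analysis}

The main tool is the following inequality, proved in Section~\ref{sec:ineq}.

\begin{lemma}\label{lem:ineq}
Let $0<\theta\le1\le s$ satisfy $2^{-\theta}+2^{-s}=1$. Every list $S$ of terms satisfies
\[\sum_i r_i^{\theta}\alpha_i^{s}\le\mu(S)^s .\]
\end{lemma}

We also use a standard form of hypercontractivity~\cite[Chapters 9 and 10]{OD14}. The case $\rho<0$ follows from the two-set version by complementing all bits of $x'$.

\begin{fact}\label{fact:hyper}
Let $x$ be uniform in a Boolean cube. Let each bit of $x'$ independently equal the corresponding bit of $x$ with probability $(1+\rho)/2$, where $|\rho|\le1$. If $A$ has density $\tau$, then $\Pr[x\in A,\ x'\in A]\le\tau^{2/(1+|\rho|)}$.
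\end{fact}

Three conventions apply here and in Section~\ref{sec:second}. First, we condition on a value of $W$ that satisfies~\eqref{eq:W}. Second, we assume that each of the $O(\log(1/\eps))$ later calls to $\Probe$ returns the variables of Lemma~\ref{lem:probe}, which fails with probability at most $0.01$. Third, we bound the expected time and stop any run that exceeds $100$ times the bound. Together these cost at most $0.12$ in failure probability.

\begin{theorem}\label{thm:main}
For every $0<\gamma\le1/2$, Problem~\ref{prob} can be solved in time
\[\tO\Big(w\,\big(m\,\eps^{-\gamma}+\eps^{-O(\log(1/\gamma))}\big)\Big).\]
All implied constants are absolute.
\end{theorem}

\begin{proof}
We may assume $\gamma\ge1/(2\log(1/\eps))$, since at that value $\eps^{-\gamma}$ is already constant. Run Algorithm~\ref{alg:one}.

Signatures are computed and looked up in a search tree in total time $\tO(mwR)$. Claim~\ref{cl:center} bounds the time spent in $\Ctr$. In the call to $\Probe$, a small term has $2^{W+\ell}\alpha_i<1$ and a large term has $2^{W+\ell}\alpha_i\le2^\ell$. Claim~\ref{cl:few} bounds the number of large terms in $\mathcal L$, and the running time follows.

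By Claim~\ref{cl:loss} and Markov's inequality, $0\le\mu-\mu(\mathcal L)\le\eps\mu/2$ except with probability $4\cdot2^{-\ell}/\eps<0.01$. Given $\mathcal L$, the quantity $2^{-W-\ell}\sum_i h_i$ has mean $\mu(\mathcal L)$ and variance at most
\[2^{-W-\ell}\mu\le2^{14-\ell}\mu^2\le\eps^2\mu^2/512.\]
By Chebyshev's inequality it is within $\eps\mu/2$ of its mean, except with probability $1/128$.
\end{proof}

\begin{claim}\label{cl:center}
$\Ctr$ can be implemented online so that it returns fewer than $2^{\ell+1}$ different terms and takes expected total time $\tO(w\,(m+2^{O(\ell)}))$.
\end{claim}

\begin{proof}
Maintain a set of large terms, called centers. Send every literal to an independent uniform unit vector of $\F_2^b$, drawn when first needed. Let $\sigma(T)$ be the sum of the vectors of the literals of $T$. For each $z\in\F_2^b$, store the list of centers $C$ with $\sigma(C)$ within Hamming distance $6\ell=b/8$ of $z$.

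On input $T$, scan the list of $\sigma(T)$ and return the first $C$ with $|T\triangle C|\le b$. If there is none, make $T$ a center, rebuild all lists with a fresh $\sigma$, and return $T$.

\emph{Number of centers.} A center with $|T\triangle C|\le6\ell$ is always on the scanned list. Hence any two centers have $|C\triangle C'|>6\ell$. It follows that $|C\cup C'|>W+3\ell$ and $\nu([C]\cap[C'])\le2^{-W-3\ell}$. If there were $2^{\ell+1}$ centers, inclusion--exclusion would give
\[\mu\ge2^{\ell+1}2^{-W-\ell}-2^{2\ell+1}2^{-W-3\ell}>2^{-W},\]
contrary to~\eqref{eq:W}. In particular, all rebuilding takes time $\tO(w2^{O(\ell)})$.

\emph{Time for scanning.} Suppose $|T\triangle C|>b$. By Fourier inversion on $\F_2^b$, the vector $\sigma(T)+\sigma(C)$ takes any given value with probability at most
\[
2^{-b}\sum_{j=0}^b\binom bj\Big|1-\frac{2j}b\Big|^{b}\le2^{1-b}\sum_{j=0}^b\binom bje^{-2j}\le2^{1-0.816b}.
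\]
A Hamming ball of radius $b/8$ has at most $2^{0.544b}$ points. So $C$ is on the list of $\sigma(T)$ with probability at most $2^{-b/4}=2^{-12\ell}$.

The centers are fixed when $\sigma$ is drawn. For each $\sigma$, the expected number of such bad pairs $(T,C)$, counted over all $m$ input terms, is thus at most $m2^{\ell+1-12\ell}$. Over the at most $2^{\ell+1}$ choices of $\sigma$, this adds up to at most $m$. Every comparison in a scan either ends the scan or involves a bad pair, and it takes time $\tO(w)$.
\end{proof}

\begin{claim}\label{cl:few}
The list $\mathcal L$ contains at most $\eps^{-O(\log(1/\gamma))}$ large terms.
\end{claim}

\begin{proof}
Fix a center $C$ and a core $K=T\cap C$ that occurs with it. Consider the assignments that satisfy $T$ and falsify every literal of $C\setminus T$. They form a nonempty subcube of the union, of measure at least $2^{-W-\ell-b}$. Among the literals of $C$ they satisfy exactly those in $K$, so different cores give disjoint subcubes. By~\eqref{eq:W}, at most $2^{\ell+b}$ cores occur with $C$.

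The last entry of a signature is a set of at most $b$ out of $2k$ literals. Hence at most
$R\cdot2^{\ell+1}\cdot2^{\ell+b}\cdot(2ek/b)^b$
signatures occur. Each large term in $\mathcal L$ introduces a new one. The claim follows because $k/b=O(1/\gamma)$ and $b=O(\log(1/\eps))$.
\end{proof}

A coloring $\pi$ turns each $y\in\{0,1\}^k$ into an assignment $x^\pi(y)$, which gives each variable the value of its image literal.

\begin{claim}\label{cl:hit}
If a subset $A$ of a Boolean cube has density $e^{-L}$, then
\[\Pr_\pi[\,x^\pi(y)\in A\text{ for some }y\,]\ge\tfrac12e^{-2L^2/k}.\]
\end{claim}

\begin{proof}
Let $Z$ be the fraction of $y$ with $x^\pi(y)\in A$, so that $\E Z=e^{-L}$. Suppose $y$ and $y'$ agree in a fraction $(1+\rho)/2$ of the positions. Then $(x^\pi(y),x^\pi(y'))$ is distributed as in Fact~\ref{fact:hyper}, so both points lie in $A$ with probability at most $e^{-2L/(1+|\rho|)}\le e^{-2L}e^{2L|\rho|}$. For independent uniform $y,y'$, the number $\rho$ is an average of $k$ random signs. Therefore
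\[
\frac{\E Z^2}{(\E Z)^2}\le\E e^{2L|\rho|}\le2\cosh(2L/k)^k\le2e^{2L^2/k}.
\]
Now apply $\Pr[Z>0]\ge(\E Z)^2/\E Z^2$.
\end{proof}

\begin{claim}\label{cl:loss}
$\E[\mu-\mu(\mathcal L)]\le2^{1-\ell}\mu$.
\end{claim}

\begin{proof}
Here $P_i$ and $r_i$ refer to the input list. Every point lost from the union lies in $P_i$ for some discarded large term $T_i$. We distinguish two cases.

\emph{Large terms with $r_i<2^{-4\ell}$.} Use Lemma~\ref{lem:ineq} with $s=2$ and $\theta=\log(4/3)<1/2$. A large term has $\alpha_i\ge2^{-\ell}\mu$, so
\[
\nu(P_i)=r_i^\theta\alpha_i^2\cdot\frac{r_i^{1-\theta}}{\alpha_i}\le r_i^\theta\alpha_i^2\cdot\frac{2^{-\ell}}{\mu}.
\]
By the lemma, these sets $P_i$ have total measure at most $2^{-\ell}\mu$.

\emph{Large terms with $r_i\ge2^{-4\ell}$.} Condition on the randomness of $\Ctr$, which fixes all cores. Regard $[K_i]$ as a cube on the variables not in $K_i$. In this cube $P_i$ has density at least $r_i2^{-b}\ge2^{-52\ell}$. By Claim~\ref{cl:hit} and the choice of $k$, each $\pi_t$ has probability at least $\eps^\gamma/2$ of producing a point $x^{\pi_t}(y)\in P_i$, where the variables of $K_i$ are set to satisfy $K_i$.

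Suppose that this happens. Then $y$ satisfies $\pi_t(T_i\setminus K_i)$. An earlier term with the same $t$-th signature would also contain the point $x^{\pi_t}(y)$, contradicting the definition of $P_i$. So the signature is new and $T_i$ is kept. Hence $T_i$ is discarded with probability at most $(1-\eps^\gamma/2)^R\le2^{-\ell}$, and the expected loss from these terms is at most $2^{-\ell}\mu$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:ineq}}\label{sec:ineq}

Put $\beta=2^{-s}=1-2^{-\theta}\le1/2$. For $u\ge v\ge0$ we have
\begin{equation}\label{eq:two}
\Big(\frac{u+v}2\Big)^{\theta}\le(1-\beta)u^\theta+\beta v^\theta,
\qquad
\Big(\frac{u+v}2\Big)^{s}\ge\beta u^s+(1-\beta)v^s .
\end{equation}
To see this, scale to $u=1$ and consider $f_q(t)=((1+t^{1/q})/2)^q$ on $[0,1]$. Its derivative is $2^{-q}(1+t^{-1/q})^{q-1}$, so $f_q$ is convex for $q\le1$ and concave for $q\ge1$. Comparing $f_q(v^q)$ with the chord through $f_q(0)=2^{-q}$ and $f_q(1)=1$ gives~\eqref{eq:two}.

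Write $\Phi(S)=\sum_ir_i^\theta\alpha_i^s$. We use induction on $n$. For $n=0$, both $\Phi(S)$ and $\mu(S)$ equal $0$ if the list is empty and $1$ otherwise.

For $n\ge1$, form three lists on $n-1$ variables. The lists $S^0$ and $S^1$ arise by setting $x_n$ to $0$ and to $1$, and removing the falsified terms. The list $S^*$ arises by deleting every term that mentions $x_n$. We claim that
\begin{equation}\label{eq:rec}
\Phi(S)\le\beta\,\Phi(S^0)+\beta\,\Phi(S^1)+(1-2\beta)\,\Phi(S^*),
\end{equation}
and we check this term by term.

A term that mentions $x_n$ survives in exactly one of $S^0$ and $S^1$, with the same $r_i$ and with $\alpha_i$ doubled. Since $\beta2^s=1$, it contributes equally to both sides.

Any other term appears in all three lists with the same $\alpha_i$. Its new fractions there satisfy $r_i=(r_i^0+r_i^1)/2$ and $r_i^*\ge\max(r_i^0,r_i^1)$. The first inequality in~\eqref{eq:two} gives
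\[r_i^\theta\le\beta(r_i^0)^\theta+\beta(r_i^1)^\theta+(1-2\beta)(r_i^*)^\theta .\]
This proves~\eqref{eq:rec}.

Finally, let $u\ge v$ be the two numbers $\mu(S^0)$ and $\mu(S^1)$. Then $\mu(S)=(u+v)/2$ and $\mu(S^*)\le v$. By~\eqref{eq:rec}, the induction hypothesis and the second inequality in~\eqref{eq:two},
\[\Phi(S)\le\beta u^s+(1-\beta)v^s\le\mu(S)^s .\]
This completes the proof. \qed

\medskip
The exponents cannot be improved. For $x_1\vee\dots\vee x_n$, the sum $\Phi$ tends to $2^{-s}/(1-2^{-\theta})$, which exceeds $1$ whenever $2^{-\theta}+2^{-s}>1$.

\section{An Algorithm for Very High Accuracy}\label{sec:second}

When $1/\eps$ is a large power of $m$, the additive term in Theorem~\ref{thm:main} dominates. The next algorithm covers this range too. It repeatedly doubles the sample size, and it retires a term once that term is expensive and adds few new points. The part of the union lost in each round is estimated separately.

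Let $\eta=c\,\eps^2/\log(2/\eps)$ for a sufficiently small absolute constant $c>0$. Set
\[
J=\lceil\log(1/\eta)\rceil,\qquad B=\eta^{-1/\log3},\qquad G=m^{0.28},\qquad \lambda_j=(\eta2^j/G)^2,\qquad a_i=2^W\alpha_i .
\]

\begin{algorithm}[ht]
\caption{}\label{alg:two}
\begin{algorithmic}[1]
\Statex \textbf{Input} Terms $T_1,\dots,T_m$, $\eps$
\State $W\gets\Scale$; $S_0\gets(T_1,\dots,T_m)$; $S_{J+1}\gets$ empty list
\For{$j=0$ to $J-1$}
 \State $(h_i)\gets\Probe(S_j,W+j)$
 \State $S_{j+1}\gets$ the terms $T_i$ of $S_j$ with $2^ja_i\le B$ or $h_i\ge\lambda_j2^ja_i$
\EndFor
\For{$j=0$ to $J$}
 \State $(h_i)\gets\Probe(S_{j+1}\text{ followed by }S_j\setminus S_{j+1},\ W+j)$
 \State $Z_j\gets2^{-j}\sum_{T_i\in S_j\setminus S_{j+1}}h_i$
\EndFor
\State \textbf{Output} $2^{n-W}\sum_jZ_j$
\end{algorithmic}
\end{algorithm}

\subsection{Theoretical Analysis}

\begin{theorem}\label{thm:second}
Algorithm~\ref{alg:two} solves Problem~\ref{prob} in time
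\[\tO\big(mw+m\,\eps^{-\log_34}+m^{0.56}\eps^{-2}\big),\qquad\text{where }\log_34<1.262 .\]
\end{theorem}

\begin{proof}
Let $\Delta_j=2^W(\mu(S_j)-\mu(S_{j+1}))$. Given all the lists, the $Z_j$ are independent, with means $\Delta_j$ and variances at most $2^{-j}\Delta_j$. The means always sum to $2^W\mu\ge2^{-14}$. By Claim~\ref{cl:var}, the variance of $\sum_jZ_j$ is at most $6(J+1)\eta$. For small enough $c$ this is below $(2^{-14}\eps)^2/100$, and Chebyshev's inequality gives the required accuracy.

A call at level $j$ costs $\tO(mw+2^j\sum_{T_i\in S_j}a_i)$. At level $0$ the sum is at most $m$, since $a_i\le1$. At the other levels it is bounded by Claim~\ref{cl:cost}. The expected total time is $\tO(mw+mB+G^2/\eta)$, as stated.
\end{proof}

In both claims we condition on $S_j$. The sums range over that list, and $r_i$ refers to it. The counts $h_i$ are those of the first loop, so $\E h_i=2^jr_ia_i$.

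Recall that $a_i\le\alpha_i/\mu$ and $\mu(S_j)\le\mu$. Apply Lemma~\ref{lem:ineq} with the exponents $(\theta,2)$, where $\theta=2-\log3$. Apply it again with $(\vartheta,2\vartheta)$, where $\vartheta=\log\frac{1+\sqrt5}2$, to get $\sum_i(r_ia_i^2)^\vartheta\le1$. Together with H\"older's inequality, these give
\begin{equation}\label{eq:use}
\sum_ir_i^\theta a_i^2\le1,\qquad\sum_ia_i\sqrt{r_i}\le m^{1-1/(2\vartheta)}\le G .
\end{equation}

\begin{claim}\label{cl:var}
$\E[2^{-j}\Delta_j]\le6\eta$ for $0\le j\le J$.
\end{claim}

\begin{proof}
For $j=J$ use $\Delta_J\le1$. For $j<J$, the number $\Delta_j$ is at most the sum of $r_ia_i$ over the terms retired in round $j$.

By~\eqref{eq:use}, the terms with $r_i<2\lambda_j$ contribute at most $2^{-j}\sqrt{2\lambda_j}\,G=\sqrt2\,\eta$ to $2^{-j}\Delta_j$.

A term with $r_i\ge2\lambda_j$ is retired only if $2^ja_i>B$ and $h_i<\E h_i/2$. By Chebyshev's inequality the latter event has probability at most $4/(2^jr_ia_i)$. The expected contribution of such a term is therefore at most
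\[
2^{-j}\min(r_ia_i,\,4\cdot2^{-j})\le4(r_ia_i)^\theta2^{-j(2-\theta)}
=4r_i^\theta a_i^2\,(2^ja_i)^{-\log3}\le4\eta\,r_i^\theta a_i^2 .
\]
By~\eqref{eq:use}, these contributions sum to at most $4\eta$.
\end{proof}

\begin{claim}\label{cl:cost}
$\E\big[2^j\sum_{T_i\in S_{j+1}}a_i\big]\le mB+G^2/\eta$ for $0\le j<J$.
\end{claim}

\begin{proof}
The terms with $2^ja_i\le B$ contribute at most $mB$. By Markov's inequality, any other term is kept with probability at most $\min(1,r_i/\lambda_j)\le\sqrt{r_i/\lambda_j}$. By~\eqref{eq:use}, those terms contribute at most $2^jG/\sqrt{\lambda_j}=G^2/\eta$ in expectation.
\end{proof}

\section{The Sampling Subroutines}\label{sec:probe}

There is a direct version of $\Probe$ that is slower by a factor $\mathrm{poly}(w)$. Choose a uniformly random affine map $V:\F_2^D\to\F_2^n$. Its values are uniform and pairwise independent. For each term, list the solutions of the linear system $V(z)\in[T_i]$, and let $h_i$ count those not listed before. To make the time linear in $w$, we use a separate sample for each cluster of similar terms.

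\begin{fact}[Sparse covers~\cite{ABCP98}]\label{fact:cover}
In a graph with $N$ vertices and $M$ edges, one can find in time $(N+M)\log^{O(1)}N$ a family of vertex sets, called clusters, with the following properties. Each cluster has diameter $O(\log N)$. Each vertex lies in $O(\log N)$ clusters. Each vertex has a home cluster that contains its ball of radius $2$.
\end{fact}

\begin{proof}[Proof of Lemma~\ref{lem:probe}]
Let $\Lambda=\log(mw/\eps)$, and let $d$ be a sufficiently large constant multiple of $\Lambda$. Call $T$ and $T'$ \emph{near} if $|T\triangle T'|\le d$. Terms that are not near satisfy $\nu([T]\cap[T'])\le2^{-w_0-d/2}$.

\emph{Clustering.} In each of $O(\Lambda)$ rounds, select every literal independently with probability $1/(2d)$, and group the terms by their selected literals. In one round, a pair shares a group with probability $(1-1/(2d))^{|T\triangle T'|}$. So, except with probability $\frac12(\eps/m)^\kappa$, every near pair shares some group, and every pair sharing a group has $|T\triangle T'|=O(\Lambda^2)$.

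Apply Fact~\ref{fact:cover} to the incidence graph of terms and groups. Each term lies in $O(\Lambda)$ clusters, and its home contains all terms near it. Any two terms in a cluster have $|T\triangle T'|=O(\Lambda^3)$. We fix one term $C$ in each cluster, check this bound against $C$, and abort if it fails. All of this takes time $\tO(w|S|)$.

\emph{Sampling.} Treat the clusters independently. In the cluster of $C$, write an assignment as $(u,v)$. Here $u\in\F_2^{C}$ records which literals of $C$ are false, and $v$ gives the values of the remaining variables. Let $p=\max(0,D-|C|)$ and $q=\max(0,|C|-D)$. Choose independent uniformly random affine maps
\[
V:\F_2^C\times\F_2^p\to\F_2^{n-|C|},\qquad H:\F_2^C\times\F_2^p\to\F_2^q .
\]
A pair $(u,z)$ with $H(u,z)=0$ is a \emph{sample}, located at the assignment $(u,V(u,z))$. The number of samples located in a set $A$ is a sum of pairwise independent indicators. Its mean is $2^{p-q+|C|}\nu(A)=2^D\nu(A)$.

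Define $h_i$ as the number of samples of the home cluster of $T_i$ that are located in $P_i$. The sets $P_i$ are disjoint and the clusters are independent, so the stated mean and variance bounds hold.

\emph{Listing.} Let $T$ be a term in the cluster of $C$. The samples located in $[T]$ are the solutions of a linear system. Since $u$ must vanish outside $C\setminus T$ and $p=O(\Lambda)$, the system has $O(\Lambda^3)$ unknowns. It has $q\le w$ equations from $H$ and one for each literal of $T\setminus C$. Coefficients of $V$ and $H$ are drawn and stored when first needed. Gaussian elimination lists the solutions, written sparsely, in time $\tO(w)$ plus $\tO(1)$ per solution. This gives the expected running time.

In each cluster, go through its terms in the order of $S$ and count the samples not listed before. The count for $T_i$ in its home equals $h_i$, unless some sample of that cluster is located in $[T_i]\cap[T_j]$ for a term $T_j$ not near $T_i$. The probability that this happens for any pair is at most $m^22^{D-w_0-d/2}\le\frac12(\eps/m)^\kappa$.
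\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:scale}]
Let $x=\log(1/\mu)$, so that $\max(0,w_0-\log m)\le x\le w_0$. Call $\Probe$ on the input list for $D=\max(0,w_0-\lceil\log m\rceil),\dots,w_0+7$. Stop at the first value $D^*$ for which some $h_i$ is positive, and return $W=\max(0,D^*-7)$.

By Markov's inequality, $\Pr[D^*\le x-7]\le\sum_{D\le x-7}2^{D-x}\le1/64$. By Chebyshev's inequality, the search passes $D=\lceil x\rceil+6$ with probability at most $1/64$. Outside these two events $x-14<W\le x$, which gives~\eqref{eq:W}. Each call with $D\le x+7$ has expected cost $\tO(mw)$. Failures of $\Probe$ and a time cutoff add at most $0.02$ to the failure probability.
\end{proof}

Finally, we return to the streaming setting, with $m$, $n$ and $w$ known in advance.

\begin{theorem}\label{thm:stream}
For every $0<\gamma\le1/2$, Problem~\ref{prob} can be solved in one pass over the terms. Up to factors $\mathrm{poly}(w,\log(m/\eps))$, the total time is $m\eps^{-\gamma}+\eps^{-O(\log(1/\gamma))}$ and the space is $n\eps^{-\gamma}+\eps^{-O(\log(1/\gamma))}$.
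\end{theorem}

\begin{proof}
Use the direct version of $\Probe$. To compute $W$, record for each $D=0,\dots,w+7$ only whether the linear system of some term is solvable. The analysis of Lemma~\ref{lem:scale} is unchanged.

In parallel, run the rest of Algorithm~\ref{alg:one} for every candidate $W\in\{0,\dots,w\}$. Instead of storing $\mathcal L$, list the solutions $z$ of each kept term at once and store the distinct ones. Their number is $\sum_ih_i$, which has expectation at most $2^\ell$ under~\eqref{eq:W}. The remaining storage consists of the random maps, the tables of Claim~\ref{cl:center} and the signatures counted in Claim~\ref{cl:few}.

Stop any copy that exceeds $100$ times the expected time or space bound that holds under~\eqref{eq:W}. At the end, report the output of the copy for the computed $W$.
\end{proof}

\section{Bibliographic Remarks}\label{sec:related}

Karp and Luby~\cite{KL83} gave the first fully polynomial randomized approximation scheme for DNF counting. Karp, Luby and Madras~\cite{KLM89} improved its running time to $O(mn/\eps^2)$. Hashing-based schemes were developed in~\cite{CMV16,MSV17}, and the latter matches this bound up to logarithmic factors. Pavan, Vinodchandran, Bhattacharyya and Meel~\cite{PVBM21} applied them to streams of DNF sets. The direct version of $\Probe$ is essentially their method, which in turn follows Gibbons and Tirthapura~\cite{GT01}.

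The sampling algorithm of~\cite{MVC21}, from which~\cite{CVM22} derives, handles any sets with size, sampling and membership oracles. Nandi et al.~\cite{NVG24} improved it to about $\eps^{-2}\log^2|\Omega|$ space and update time over a universe $\Omega$. Recent extensions include~\cite{BCGK26,BBCW26}. Theorem~\ref{thm:stream} obtains its smaller amortized update time at the price of more space. Besides their oracle lower bound, Bringmann et al.~\cite{BLNRW25} achieve time $O((m+\eps^{-2})\log^{O(d)}m)$ for boxes in dimension $d$. This separates $m$ from $\eps$ in low dimension, whereas for DNF formulas the dimension is $n$.

Trevisan~\cite{Tre04} gave a deterministic linear-time algorithm for fixed width and accuracy. Gopalan, Meka and Reingold~\cite{GMR13} used sunflower sparsification for deterministic counting. The closest precedent for Lemma~\ref{lem:ineq} is the theorem of Lovett, Wu and Zhang~\cite{LWZ21}. They also study the measures $\nu(P_i)$, and they show by random restrictions and hypercontractivity that $(2+\frac1w\log\frac1\eps)^{O(w)}$ terms approximate any width-$w$ DNF within additive error $\eps$. Lemma~\ref{lem:ineq} recovers this bound. It gives $\sum_i\nu(P_i)^\theta\le(2^\theta-1)^{-w}$, after which one takes $\theta=\min(1/2,w/\log(1/\eps))$ and keeps the terms with the largest $\nu(P_i)$.

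Several other ingredients adapt known ideas. The signatures are a form of color-coding~\cite{AYZ95}. Sampling by random signed identification of variables, analyzed by hypercontractivity as in Claim~\ref{cl:hit}, appears in~\cite{ABPSS24}. The table in Claim~\ref{cl:center} follows Kushilevitz, Ostrovsky and Rabani~\cite{KOR00}. The grouping in Lemma~\ref{lem:probe} is the bit sampling of Indyk and Motwani~\cite{IM98}. The telescoping sum in Algorithm~\ref{alg:two} is a multilevel Monte Carlo estimator~\cite{Gil08}.

\end{document}
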